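\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Tan}{Tan}

\begin{document}

\title[Conical densities and rectifiability]{Conical densities and rectifiability of general measures on $\R^n$}
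\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Radon measure on $\R^n$ which gives no mass to Lipschitz images of $\R^m$ has, almost everywhere, upper density at least $c(n)\alpha^m/\log(2/\alpha)$ in every cone of aperture $\alpha$ around an $(n-m)$-plane. No doubling, density or dimension hypothesis is made, and the bound is of optimal order. We also show that a measure whose tangent measures at almost every point lie in one $m$-plane is carried by Lipschitz images of $\R^m$, and we answer a question of Cs\"ornyei, K\"aenm\"aki, Rajala, and Suomala on non-atomic measures.
\end{abstract}

\maketitle

\section{Introduction}

One of the basic theorems of geometric measure theory says that a set of finite $\HH^m$ measure is rectifiable if it has approximate tangent planes almost everywhere. It is due to Besicovitch \cite{Bes} in the plane and to Federer \cite{Fed} in general, and it is proved by means of an upper conical density estimate: a purely unrectifiable set has a definite amount of mass, at arbitrarily small scales, in each cone $X(x,r,V,\alpha)$ around an $(n-m)$-plane $V$. (The notation is explained in \S\ref{sec:not}.) Federer's argument applies to measures with positive and finite upper $m$-density. Estimates for Hausdorff and packing type measures of larger dimension are given in \cite{Sal,Mat88,KS}.

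For an arbitrary measure $\mu$ the natural quantity is
\begin{equation}\label{eq:density}
 \limsup_{r\downarrow0}\mu\bigl(X(x,r,V,\alpha)\bigr)/\mu\bigl(B(x,r)\bigr).
\end{equation}
Cs\"ornyei, K\"aenm\"aki, Rajala, and Suomala \cite{CKRS} bounded it from below when $\mu$ has Hausdorff dimension at least $s>m$. Their bound depends on $s$, and it holds for all planes $V$ at the same radii. It was later extended to packing dimension \cite{KRS} and to a positive proportion of scales \cite{SSS,KSS}. These methods average over the scales, whereas rectifiability can be destroyed on a very sparse set of scales. In fact, \cite[Example 5.5]{CKRS} is a planar measure for which \eqref{eq:density} vanishes although it charges no Lipschitz graph. The known extensions of the Besicovitch--Federer theorem accordingly involve further conditions. K\"aenm\"aki \cite{Kae} and Naples \cite{Nap} assume that $\mu$ is pointwise doubling. D\k{a}browski \cite{Dab} uses density bounds and a Dini condition. Badger and Naples \cite{BN} treat all measures, but they replace \eqref{eq:density} by a sum over all scales of ratios of masses of dyadic cubes.

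The aim of this paper is to show that the Besicovitch--Federer theorem holds for every Radon measure, provided that rectifiability is understood as Federer defined it, in terms of Lipschitz images. For singular measures, images and graphs lead to different notions. We prove that if $\mu$ gives no mass to any Lipschitz image of $\R^m$, then at $\mu$-almost every point
\begin{equation}\label{eq:intro}
 \limsup_{r\downarrow0}\frac{\mu\bigl(X(x,r,V,\alpha)\bigr)}{\mu\bigl(B(x,r)\bigr)}\ge c(n)\,\frac{\alpha^m}{\log(2/\alpha)}
\end{equation}
for all $(n-m)$-planes $V$ and all $0<\alpha\le1$. The logarithm does not appear in the classical theorem, but for general measures it cannot be removed. Our estimate is in fact strong enough to pass to blow-ups, and this yields the following criterion: \emph{if at almost every point all tangent measures of $\mu$ are supported on one and the same $m$-plane, then $\mu$ is carried by countably many Lipschitz images of $\R^m$.}

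Measures carried by Lipschitz curves were characterised by Badger and Schul \cite{BS17}. For $m\ge2$ much less is known about how Lipschitz images can be recognised; see the discussion in \cite{BN,Bad}. The constructions of Balka and Keleti \cite{BK} and of Badger and Schul \cite{BS25} require a set to be smaller than an $m$-plane in terms of covering numbers. In our situation the measure may look exactly like an $m$-plane over arbitrarily long ranges of scales. We combine a stopping time argument with a different construction, in which convex cells are used to make room in the domain for the pieces that do not fit on a graph.

The plan is as follows. Section \ref{sec:not} fixes the notation. In Section \ref{sec:atom} we treat the case $m=0$, where the measures in question are the non-atomic ones. We show that they have large density in two opposite cones at the same radii, which answers \cite[Question 5.1]{CKRS}. Section \ref{sec:main} contains the main results, Theorems \ref{thm:main} and \ref{thm:tangent}. In Section \ref{sec:ex} we show that the right-hand side of \eqref{eq:intro} is sharp up to the factor $c(n)$, and that for $m\ge1$ the cones cannot be made one-sided.

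\section{Notation and preliminaries}\label{sec:not}

Let $n\in\N$ and $m\in\{0,\ldots,n-1\}$. We write $G(n,n-m)$ for the set of linear subspaces of $\R^n$ of dimension $n-m$, $\proj_V$ for the orthogonal projection onto $V$, and $B(x,r)$ for a closed ball. Given $V\in G(n,n-m)$, a unit vector $\theta\in S^{n-1}$, and $0<\alpha\le1$, put
\begin{align*}
 X(x,V,\alpha)&=\{y\in\R^n:\dist(y-x,V)<\alpha|y-x|\},\\
 X^+(x,\theta,\alpha)&=\{y\in\R^n:(y-x)\cdot\theta>(1-\alpha^2)^{1/2}|y-x|\}.
\end{align*}
The intersections of these cones with $B(x,r)$ are denoted by $X(x,r,V,\alpha)$ and $X^+(x,r,\theta,\alpha)$. We also use the truncated cone
\[
 X^*(x,r,V,\alpha)=X(x,r,V,\alpha)\setminus B(x,r/7).
\]
The Lebesgue measure of $K\subset\R^m$ is $|K|$. Dyadic cubes in $\R^m$ are half-open, and their side length $\ell(I)$ may be any integer power of $2$. We write $3I=I+[-\ell(I),\ell(I)]^m$. Logarithms are natural.

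Measures are finite, non-zero, Borel regular outer measures, except for tangent measures, which are only locally finite. A measure $\mu$ is \emph{$m$-rectifiable} if there are Lipschitz maps $f_i\colon\R^m\to\R^n$, $i\in\N$, such that
\[
 \mu\Bigl(\R^n\setminus\bigcup_i f_i(\R^m)\Bigr)=0.
\]
It is \emph{purely $m$-unrectifiable} if $\mu(f(\R^m))=0$ for every Lipschitz map $f\colon\R^m\to\R^n$. We stress that absolute continuity with respect to $\HH^m$ is not part of these definitions. A measure is purely $m$-unrectifiable if, for example,
\begin{equation}\label{eq:lowerzero}
 \liminf_{r\downarrow0}r^{-m}\mu\bigl(B(x,r)\bigr)=0\quad\text{for $\mu$-almost every }x;
\end{equation}
see \cite[\S2.1]{Bad}. This includes the measures whose local dimension exceeds $m$ almost everywhere.

Let $T_{x,r}(y)=(y-x)/r$. A non-zero Radon measure $\nu$ is a \emph{tangent measure} of $\mu$ at $x$ if it is the weak limit of $c_i(T_{x,r_i})_\#\mu$ for some $c_i>0$ and $r_i\downarrow0$. The set of tangent measures is denoted by $\Tan(\mu,x)$; see \cite{Pre} and \cite[Chapter 14]{Mat95}.

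As is common in the analysis of non-doubling measures (see \cite{Tol}), it will be convenient to replace the mass of a ball by an average with a tail. Let $\varphi(u)=\min\{1,u^{-n-1}\}$, $\varphi(0)=1$, and
\[
 P_\mu(x,r)=\int\varphi\bigl(|y-x|/r\bigr)\,d\mu(y).
\]
Then $0<P_\mu(x,r)<\infty$ and
\begin{equation}\label{eq:growth}
 \mu\bigl(B(x,sr)\bigr)\le s^{n+1}P_\mu(x,r)\quad\text{for all }s\ge1.
\end{equation}
Our conclusions that do not mention $P_\mu$ extend to all Radon measures by restriction to large balls.

We need two known facts for Section \ref{sec:atom}. The first is the existence of doubling scales.

\begin{lemma}\label{lem:doubling}
Let $\mu$ be a measure on $\R^n$. For $\mu$-almost every $x$ there are arbitrarily small $r>0$ with $\mu(B(x,4r))\le4^{n+1}\mu(B(x,r))$.
\end{lemma}

\begin{proof}
If this fails at $x$, then iteration gives $\mu(B(x,r))=O(r^{n+1})$ as $r\downarrow0$. By differentiation with respect to Lebesgue measure, the set where $r^{-n}\mu(B(x,r))\to0$ is $\mu$-null.
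\end{proof}

The second is a theorem of Erd\H{o}s and F\"uredi \cite{EF}, in the form given in \cite[Lemma 4.2]{CKRS}.

\begin{lemma}\label{lem:EF}
For $n\in\N$ and $0<\alpha\le1$ there is $q=q(n,\alpha)\in\N$ with the following property. Among any $q$ distinct points of $\R^n$ one can find $x_0,x_1,x_2$ such that $x_1\in X^+(x_0,\theta,\alpha)$ and $x_2\in X^+(x_0,-\theta,\alpha)$ for some $\theta\in S^{n-1}$.
\end{lemma}

\section{A conical density estimate for non-atomic measures}\label{sec:atom}

The following theorem was known for measures of positive dimension, with a constant depending on the dimension. Question 5.1 of \cite{CKRS} asks for the statement below. The proof is short: instead of looking for separated balls of large measure, we apply Lemma \ref{lem:EF} to randomly chosen points. This is the averaging argument familiar from extremal combinatorics.

\begin{theorem}\label{thm:atom}
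If $n\in\N$ and $0<\alpha\le1$, then there is $c=c(n,\alpha)>0$ such that the following holds for every non-atomic measure $\mu$ on $\R^n$. For $\mu$-almost every $x$ there is $\theta\in S^{n-1}$ with
\[
 \limsup_{r\downarrow0}\frac{\min\bigl\{\mu\bigl(X^+(x,r,\theta,\alpha)\bigr),\mu\bigl(X^+(x,r,-\theta,\alpha)\bigr)\bigr\}}{\mu\bigl(B(x,r)\bigr)}>c.
\]
\end{theorem}

\begin{proof}
Choose a finite set $\Theta\subset S^{n-1}$ such that each cone $X^+(0,\zeta,\alpha/2)$ is contained in $X^+(0,\theta,\alpha)$ for some $\theta\in\Theta$. Let $q=q(n,\alpha/2)$ and $c=(4^{n+2}q^3\#\Theta)^{-1}$. For $k\in\N$, let $E_k$ be the Borel set of points $x$ such that
\begin{equation}\label{eq:anti}
 \min_\pm\mu\bigl(X^+(x,s,\pm\theta,\alpha)\bigr)\le2c\,\mu\bigl(B(x,s)\bigr)
\end{equation}
for all $\theta\in\Theta$ and all rational $0<s<1/k$. It suffices to show that every $E_k$ is $\mu$-null.

Suppose that $\mu(E_k)>0$. By the density theorem \cite[Corollary 2.14]{Mat95} and Lemma \ref{lem:doubling}, there are $z\in E_k$ and $0<r<1/(3k)$ such that the set $F=E_k\cap B(z,r)$ satisfies
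\[
 \mu(F)>\tfrac12\,4^{-n-1}\mu\bigl(B(z,4r)\bigr).
\]
Choose $q$ independent points with distribution $\nu=\mu|_F/\mu(F)$. Since $\nu$ has no atoms, they are almost surely distinct. By Lemma \ref{lem:EF} and a union bound over the ordered triples and over $\Theta$,
\[
 1\le q^3\sum_{\theta\in\Theta}\int\nu\bigl(X^+(x,\theta,\alpha)\bigr)\,\nu\bigl(X^+(x,-\theta,\alpha)\bigr)\,d\nu(x).
\]
Hence the integrand is at least $(q^3\#\Theta)^{-1}$ for some $x\in F$ and $\theta\in\Theta$. The same is then true of each of its two factors. Take a rational $s\in[2r,3r]$. As $F\subset B(x,s)\subset B(z,4r)$, we get
\[
 \min_\pm\mu\bigl(X^+(x,s,\pm\theta,\alpha)\bigr)\ge\frac{\mu(F)}{q^3\#\Theta}>2c\,\mu\bigl(B(x,s)\bigr),
\]
contrary to \eqref{eq:anti}.
\end{proof}

\section{Purely unrectifiable measures}\label{sec:main}

Throughout this section $n\ge2$ and $m\in\{1,\ldots,n-1\}$. Our main result is the following.

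\begin{theorem}\label{thm:main}
There is $c=c(n)>0$ with the following property. Let $\mu$ be a measure on $\R^n$, and let $Z$ be the set of points $x$ for which there are $V\in G(n,n-m)$ and $0<\alpha\le1$ with
\begin{equation}\label{eq:small}
 \limsup_{r\downarrow0}\frac{\mu\bigl(X^*(x,r,V,\alpha)\bigr)}{P_\mu(x,r)}<\frac{c\,\alpha^m}{\log(2/\alpha)}.
\end{equation}
Then $\mu$-almost all of $Z$ can be covered by countably many Lipschitz images of $\R^m$.

In particular, if $\mu$ is purely $m$-unrectifiable, then for $\mu$-almost every $x$ we have
\[
 \limsup_{r\downarrow0}\frac{\mu\bigl(X(x,r,V,\alpha)\bigr)}{\mu\bigl(B(x,r)\bigr)}\ge\frac{c\,\alpha^m}{\log(2/\alpha)}
\]
for all $V\in G(n,n-m)$ and $0<\alpha\le1$.
\end{theorem}

The second assertion follows from the first, because $X^*(x,r,V,\alpha)\subset X(x,r,V,\alpha)$ and $P_\mu(x,r)\ge\mu(B(x,r))$. The stronger form \eqref{eq:small} is what we need for tangent measures, which carry no information about the strongly non-doubling scales.

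\begin{theorem}\label{thm:tangent}
Let $\mu$ be a measure on $\R^n$. Suppose that for $\mu$-almost every $x$ there are $V\in G(n,n-m)$ and $0<\alpha\le1$ such that $\nu(X(0,V,\alpha))=0$ for all $\nu\in\Tan(\mu,x)$. Then $\mu$ is $m$-rectifiable.

In particular, $\mu$ is $m$-rectifiable if for $\mu$-almost every $x$ some linear $m$-plane contains the supports of all $\nu\in\Tan(\mu,x)$.
\end{theorem}

We begin with two geometric lemmas which produce the Lipschitz maps. It is easier to build their inverses. Call a map $g$ \emph{expanding} if $|g(x)-g(y)|\ge|x-y|$ for all $x$ and $y$; no continuity is required. For a finite set $G\subset\R^n$, let
\[
 \CC(G)=\inf\{s^m:s>0\text{ and there is an expanding map }G\to[0,s]^m\}.
\]
Note that $\CC(G)=0$ if $G$ has at most one point. The first lemma says that a cube can be cut up and fitted into any convex set of comparable volume.

\begin{lemma}\label{lem:fold}
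There is $C_0=C_0(m)\ge1$ such that if $s>0$ and $K\subset\R^m$ is a compact convex set with $|K|\ge C_0s^m$, then there is an expanding map $[0,s]^m\to K$.
\end{lemma}

\begin{proof}
We may assume that $s=1$. For $b\in(0,\infty)^m$ write $R(b)=\prod_i[0,b_i]$. By John's ellipsoid theorem, $K$ contains a rectangular box whose volume is at least a constant multiple of $|K|$, the constant depending only on $m$. So if $C_0$ is large, $K$ contains an isometric copy of $R(5^ma)$ for some $a$ with $\prod_ia_i=1$.

Suppose that $i\ne j$, $b_j\le b_i$, and $\lambda\ge1$. Let $b'$ be obtained from $b$ by replacing $b_i$ with $\lambda b_i$ and $b_j$ with $h=b_j/\lambda$. If $e_1,\ldots,e_m$ is the standard basis, then
\[
 x\mapsto x+\lfloor x_j/h\rfloor\,(4b_ie_i-he_j)
\]
maps $R(b)$ into $R(5b')$. This map is expanding. Indeed, two points with the same value of $\lfloor x_j/h\rfloor$ are translated by the same vector. If the values at $x$ and $y$ differ by $l\ge1$, then the $i$th coordinates of the images differ by at least $(4l-1)b_i\ge3lb_i$, while
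\[
 |x_i-y_i|+|x_j-y_j|\le b_i+(l+1)h\le3lb_i,
\]
and the remaining coordinates are unchanged.

Start from $b=(1,\ldots,1)$, and keep $\prod_ib_i=1$ with each $b_i$ between $1$ and $a_i$. If $b\ne a$, there are $i$ and $j$ with $a_j<b_j\le1\le b_i<a_i$. Apply the above with $\lambda=\min\{a_i/b_i,b_j/a_j\}$. After this, at least one more coordinate of $b$ agrees with that of $a$. Composing at most $m$ such maps, suitably rescaled, gives an expanding map from $[0,1]^m$ to $R(5^ma)$.
\end{proof}

The second lemma is the key to the construction. Given pieces sitting over points of a cube, it gives each piece as much room as it needs, however close together the points are. The convex partition in the proof is the one from semi-discrete optimal transport, see \cite{AHA}. That the identity plus a monotone map is expanding is an observation of Minty \cite{Min}. The inverses of such maps were recently used by G\'asp\'ar \cite{Gas} to map sets of positive measure onto cubes.

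\begin{lemma}\label{lem:insert}
There is $C_1=C_1(n)\ge1$ with the following property. Let $G\subset\R^n$ be a finite set partitioned into non-empty sets $G_1,\ldots,G_k$. Suppose that $z_1,\ldots,z_k$ are points in an axis-parallel cube of side length $s$ in $\R^m$ such that
\[
 |x-y|\le|z_i-z_j|\quad\text{whenever }x\in G_i,\ y\in G_j,\text{ and }i\ne j.
\]
Then $\CC(G)\le C_1\bigl(s^m+\sum_j\CC(G_j)\bigr)$.
\end{lemma}

\begin{proof}
Let $\tau>0$ and $v_j=C_0(\CC(G_j)+\tau)$, and let $Q\subset\R^m$ be a closed axis-parallel cube of volume $\sum_jv_j$. For $b\in\R^k$ put
\begin{align*}
 \Psi(b)&=\int_Q\max_j(p\cdot z_j-b_j)\,dp+\sum_jv_jb_j,\\
 K_j(b)&=\{p\in Q:p\cdot z_j-b_j\ge p\cdot z_i-b_i\text{ for all }i\}.
\end{align*}
The points $z_j$ are distinct, so for almost every $p$ the maximum is attained at a single index. Hence $\Psi$ is continuously differentiable and $\partial\Psi/\partial b_j=v_j-|K_j(b)|$. Adding the same number to all $b_j$ does not change $\Psi$. On the set where $\min_jb_j=0$, the difference $\Psi(b)-\sum_jv_jb_j$ is bounded below. Therefore $\Psi$ attains its minimum. At a minimum point the compact convex sets $K_j=K_j(b)$ satisfy $|K_j|=v_j$. Adding two of the inequalities that define these sets gives
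\begin{equation}\label{eq:monotone}
 (p-p')\cdot(z_i-z_j)\ge0\quad\text{for }p\in K_i\text{ and }p'\in K_j.
\end{equation}

By Lemma \ref{lem:fold} there are expanding maps $g_j\colon G_j\to K_j$. Define $g(x)=z_j+g_j(x)$ for $x\in G_j$. If $x\in G_i$, $y\in G_j$, and $i\ne j$, then \eqref{eq:monotone} gives $|g(x)-g(y)|\ge|z_i-z_j|\ge|x-y|$. Thus $g$ is expanding on $G$. Its image lies in a cube of side length $s+|Q|^{1/m}$, so $\CC(G)\le2^m(s^m+\sum_jv_j)$. Let $\tau\downarrow0$.
\end{proof}

Each use of Lemma \ref{lem:insert} costs a factor $C_1$. The next proposition shows that small conical densities pay for this loss. It splits a set into a part which lies on a Lipschitz graph and countably many smaller pieces. Some of the pieces have a much larger density than the original set, and the others have little mass in total. Both kinds are small when measured by a weighted geometric mean of size and mass. The covering of a tall cylinder by two cones, used in the proof, comes from the classical argument; see \cite[Lemma 15.14]{Mat95}.

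\begin{proposition}\label{prop:step}
There is $c=c(n)>0$, and for each $0<\alpha\le1$ there is a number $A$ with $2\le\log A\le C(n)\log(2/\alpha)$, such that the following holds. Let $\mu$ be a measure on $\R^n$ and $V\in G(n,n-m)$. Put
\[
 \eps=\frac{c\,\alpha^m}{\log(2/\alpha)},\qquad t=\frac1{\log A},\qquad\Phi\bigl(B(x,r)\bigr)=r^{mt}P_\mu(x,r)^{1-t}.
\]
Suppose that $F$ is a subset of a ball $B$ of radius $r$ and that
\begin{equation}\label{eq:hyp}
 \mu\bigl(X^*(x,s,V,\alpha)\bigr)\le\eps P_\mu(x,s)\quad\text{for all }x\in F\text{ and }0<s\le6r.
\end{equation}
Then there are at most countably many disjoint sets $F_j\subset F$ and balls $B_j\supset F_j$ of radius at most $r/2$ such that
\begin{enumerate}
\item\label{it:phi} $\sum_j\Phi(B_j)\le\Phi(B)/(2C_1)$,
\item\label{it:cont} $\CC(G)\le C_1\bigl((A^{2n+2}r)^m+\sum_j\CC(G\cap F_j)\bigr)$ for every finite $G\subset F$.
\end{enumerate}
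\end{proposition}

\begin{proof}
After a similarity and a multiplication of $\mu$ by a constant, we may assume that $B=B(0,1)$ and $P_\mu(0,1)=1$, so that $\Phi(B)=1$. Identify $V^\perp$ with $\R^m$ and write $\pi=\proj_{V^\perp}$. Let
\[
 D=8m/\alpha,\qquad A=A_0D^{2n},\qquad M=A^\kappa,
\]
where $\kappa\ge1$ and $A_0\ge10^{n+1}$ will be chosen later, depending only on $n$. In this proof, $C$ denotes constants which depend only on $n$ and are independent of the choice of $\kappa$, $A_0$, and $c$.

\emph{Step 1: Stopping cubes.} Let $\sigma=\pi_\#(\mu|_{B(0,10)})$. By \eqref{eq:growth}, $\sigma(\R^m)\le10^{n+1}$. For $z\in\R^m$, let $\MM(z)$ be the supremum of $\sigma(3I)/|I|$ over the dyadic cubes $I\ni z$. The weak type inequality for the Hardy--Littlewood maximal function gives
\begin{equation}\label{eq:weak}
 |\{\MM>u\}|\le C/u\quad\text{for all }u>0.
\end{equation}
Call a dyadic cube $I$ which meets $\pi(F)$ \emph{heavy} if $\sigma(3I)>M|I|$. Call it \emph{tall} if there are $x,x'\in F\cap\pi^{-1}(3I)$ with $|x-x'|\ge D\ell(I)$. In either case $\ell(I)\le1$, and so $I\subset[-2,2]^m$. Let $\II$ be the family of maximal cubes among those which are heavy or tall. Its members are disjoint.

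Let $I\in\II$. No dyadic cube which strictly contains $I$ is heavy or tall. Applying this to the parent of $I$, we get
\begin{equation}\label{eq:parent}
 \sigma(3I)\le2^mM|I|\quad\text{and}\quad\diam\bigl(F\cap\pi^{-1}(3I)\bigr)\le2D\ell(I).
\end{equation}
Let
\[
 d(I)=1+\sup\{\sigma(3J)/|J|:J\supsetneq I\text{ dyadic}\}.
\]
Then $d(I)\le1+\min\{M,\MM(z)\}$ for all $z\in I$. By \eqref{eq:weak},
\begin{equation}\label{eq:log}
 \sum_{I\in\II}d(I)|I|\le\int_{[-2,2]^m}\bigl(1+\min\{M,\MM(z)\}\bigr)\,dz\le C\log M.
\end{equation}

We claim that
\begin{equation}\label{eq:Pbound}
 P_\mu(x,s)\le C\,d(I)s^m\quad\text{for }x\in F\cap\pi^{-1}(3I)\text{ and }\ell(I)\le s\le6.
\end{equation}
If $u\ge\ell(I)$, then the ball in $\R^m$ with centre $\pi(x)$ and radius $u$ is contained in $3J$, where $J\supsetneq I$ is the dyadic cube with $2u\le\ell(J)<4u$. So this ball has $\sigma$-measure at most $d(I)(4u)^m$. Since $\pi$ does not increase distances,
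\[
 \int_{B(0,10)}\varphi\bigl(|y-x|/s\bigr)\,d\mu(y)\le\sum_{k\ge0}2^{-k(n+1)}d(I)(2^{k+3}s)^m\le C\,d(I)s^m.
\]
For $y\notin B(0,10)$ we have $\varphi(|y-x|/s)\le(2s)^{n+1}\varphi(|y|)$. These points therefore contribute at most $(2s)^{n+1}\le Cs^m$, and \eqref{eq:Pbound} follows.

\emph{Step 2: The sets $F_j$ and the balls $B_j$.} For $I\in\II$ let $\varrho_I=\ell(I)/A\le1/2$. Let $Y_I$ be a maximal subset of $F\cap\pi^{-1}(I)$ with mutual distances larger than $\varrho_I$. By \eqref{eq:parent} and a comparison of volumes,
\begin{equation}\label{eq:count}
 \#Y_I\le(5DA)^n\le A^{2n}.
\end{equation}
Partition $F\cap\pi^{-1}(I)$ into sets indexed by $y\in Y_I$, the set with index $y$ being contained in $B(y,\varrho_I)$. These sets and balls, for all $I\in\II$, are the $F_j$ and the $B_j$.

Let $T_I=\bigcup_{y\in Y_I}B(y,\ell(I))$. Then $T_I\subset B(0,2)$ and $\pi(T_I)\subset3I$. As $Y_I$ is $\varrho_I$-separated and $\varphi$ decays with exponent $n+1$, we have $\sum_{y\in Y_I}\varphi(|p-y|/\varrho_I)\le C$ for every $p\in\R^n$. If $p\notin T_I$ and $y\in Y_I$, then
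\[
 \varphi(|p-y|/\varrho_I)=A^{-n-1}\varphi(|p-y|/\ell(I)).
\]
Using \eqref{eq:Pbound}, \eqref{eq:count}, and $D^n\le A^{1/2}$, we obtain
\begin{equation}\label{eq:children}
\begin{split}
 \sum_{y\in Y_I}P_\mu(y,\varrho_I)&\le C\mu(T_I)+A^{-n-1}\sum_{y\in Y_I}P_\mu\bigl(y,\ell(I)\bigr)\\
 &\le C\mu(T_I)+CA^{-1/2}d(I)|I|.
\end{split}
\end{equation}

\emph{Step 3: Proof of \eqref{it:phi}.} Let $\II_1$ consist of the heavy cubes of $\II$, and let $\II_2=\II\setminus\II_1$. The cubes of $\II_1$ lie in $\{\MM>M\}$, so their total volume is at most $C/M$. For each of them, $\mu(T_I)\le\sigma(3I)\le2^mM|I|$ and $d(I)\le2M$. By \eqref{eq:count} and \eqref{eq:children},
\begin{equation}\label{eq:heavy}
 \sum_{I\in\II_1}\sum_{y\in Y_I}\varrho_I^m\le CA^{2n-\kappa},\qquad\sum_{I\in\II_1}\sum_{y\in Y_I}P_\mu(y,\varrho_I)\le C.
\end{equation}

Now let $I\in\II_2$ and $\ell=\ell(I)$. Since $I$ is tall, there are $x,x'\in F\cap\pi^{-1}(3I)$ with $|x-x'|\ge D\ell$. In particular $3D\ell\le6$. Let $p\in T_I$. By \eqref{eq:parent}, $p$ is within distance $3D\ell$ of both $x$ and $x'$. Its distance from one of them, say $x$, is at least $D\ell/2$, which exceeds $3D\ell/7$. Moreover,
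\[
 \dist(p-x,V)=|\pi(p)-\pi(x)|\le3\sqrt m\,\ell<\alpha D\ell/2\le\alpha|p-x|.
\]
This shows that
\[
 T_I\subset X^*(x,3D\ell,V,\alpha)\cup X^*(x',3D\ell,V,\alpha).
\]
Hence $\mu(T_I)\le C\eps D^md(I)|I|$ by \eqref{eq:hyp} and \eqref{eq:Pbound}. Put $\beta=(\eps D^m+A^{-1/2})\kappa\log A$. Then \eqref{eq:log}, \eqref{eq:count}, and \eqref{eq:children} give
\begin{equation}\label{eq:tall}
 \sum_{I\in\II_2}\sum_{y\in Y_I}\varrho_I^m\le CA^{2n},\qquad\sum_{I\in\II_2}\sum_{y\in Y_I}P_\mu(y,\varrho_I)\le C\beta.
\end{equation}

Apply H\"older's inequality separately to \eqref{eq:heavy} and \eqref{eq:tall}. Since $A^t=e$ and $t\le1/2$, there is $C_2=C_2(n)$ such that
\[
 \sum_j\Phi(B_j)\le C_2\bigl(e^{-\kappa}+\beta^{1/2}\bigr)\quad\text{if }\beta\le1.
\]
We can now fix the parameters. Choose $\kappa\ge1$ and $0<\beta_0<1$ so that $C_2(e^{-\kappa}+\beta_0^{1/2})\le1/(2C_1)$. Then choose $A_0\ge10^{n+1}$ so that $\kappa u^{-1/2}\log u\le\beta_0/2$ for all $u\ge A_0$. With this choice $\log A\le C(n)\log(2/\alpha)$, so
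\[
 \eps D^m\kappa\log A\le c\,(8m)^m\kappa\,C(n).
\]
This is at most $\beta_0/2$ if $c=c(n)$ is small enough. Thus $\beta\le\beta_0$, and \eqref{it:phi} holds.

\emph{Step 4: Proof of \eqref{it:cont}.} Partition $G$ into pieces, namely the non-empty sets $G\cap F_j$ and the singletons $\{x\}$ with $x\in G\setminus\bigcup_jF_j$. We attach a point of $[-2,2]^m$ to each piece. To a singleton $\{x\}$ of the second kind we attach $\pi(x)$, which lies in no cube of $\II$. To the at most $A^{2n}$ pieces which come from a cube $I\in\II$ we attach points at mutual distances at least $\ell(I)/(2A^{2n})$, chosen in the cube concentric with $I$ and of half its side length.

Let $x$ and $x'$ belong to different pieces, with attached points $z$ and $z'$. We claim that
\begin{equation}\label{eq:sep}
 |x-x'|\le A^{2n+1}|z-z'|.
\end{equation}
If both pieces come from the same cube $I$, then by \eqref{eq:parent} we have $|x-x'|\le2D\ell(I)\le4DA^{2n}|z-z'|$, which gives \eqref{eq:sep}.

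Otherwise, let $\ell$ and $\ell'$ be the side lengths of the cubes from which the pieces come, taken to be $0$ for pieces of the second kind. Let $\delta=\|z-z'\|_\infty$. If the first piece comes from $I$, then $z'\notin I$ and so $\ell\le4\delta$. In the same way $\ell'\le4\delta$. Therefore $\|\pi(x)-\pi(x')\|_\infty\le9\delta$. Let $J\ni\pi(x)$ be any dyadic cube with $\ell(J)>9\delta$. Then $\pi(x')\in3J$. Since $\ell(J)>\ell$, the cube $J$ is not contained in a cube of $\II$, so it is not tall. Hence $|x-x'|<D\ell(J)$. Taking the infimum over $J$ gives $|x-x'|\le18D\delta$, and \eqref{eq:sep} follows.

After multiplication by $A^{2n+1}$, the attached points lie in a cube of side length $4A^{2n+1}\le A^{2n+2}$. Now \eqref{it:cont} follows from Lemma \ref{lem:insert}.
\end{proof}

Iterating the proposition gives a quantitative version of Theorem \ref{thm:main}. The only pieces that have to be discarded are those of very low density.

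\begin{proposition}\label{prop:quant}
Let $\mu$, $V$, $\alpha$, and $\eps$ be as in Proposition \ref{prop:step}, and suppose that $F\subset B(x_0,r)$ satisfies \eqref{eq:hyp}. Then for each $0<\eta<1$ there is a map $f\colon[0,1]^m\to\R^n$, with Lipschitz constant at most $(2/\eta)^{C(n)\log(2/\alpha)}r$, such that
\[
 \mu\bigl(F\setminus f([0,1]^m)\bigr)\le\eta P_\mu(x_0,r).
\]
\end{proposition}

\begin{proof}
We may assume that $r=1$ and $P_\mu(x_0,1)=1$. The pair $(F,B(x_0,1))$ forms generation $0$. The pairs $(F_j,B_j)$ given by Proposition \ref{prop:step} again satisfy its hypothesis, so we may apply it repeatedly. For each $k\ge0$ we obtain a countable family of pairs $(F_w,B_w)$, $w\in W_k$, where $F_w\subset B_w=B(x_w,r_w)$, $r_w\le2^{-k}$, and
\begin{equation}\label{eq:decay}
 \sum_{w\in W_k}\Phi(B_w)\le(2C_1)^{-k}.
\end{equation}
Let $\Lambda=(2/\eta)^{1/t}$, and call $w$ \emph{sparse} if $r_w^m>\Lambda P_\mu(x_w,r_w)$. If $w$ is sparse, then
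\[
 \mu(F_w)\le P_\mu(x_w,r_w)\le\Lambda^{-t}\Phi(B_w)=\tfrac\eta2\Phi(B_w).
\]
Let $F'$ be what is left of $F$ after removing $F_w$ for all sparse $w$ of all generations. By \eqref{eq:decay}, $\mu(F\setminus F')\le\eta$. We may assume that $F'\ne\emptyset$.

Let $G\subset F'$ be finite. If $F_w$ meets $G$, then $w$ is not sparse, and so $r_w^m\le\Lambda^{1-t}\Phi(B_w)\le\Lambda\Phi(B_w)$. Using Proposition \ref{prop:step}\eqref{it:cont} in the first $N$ generations, we get
\[
 \CC(G)\le A^{(2n+2)m}\sum_{k=0}^{N-1}C_1^{k+1}\sum_{w\in W_k}\Lambda\Phi(B_w)+C_1^N\sum_{w\in W_N}\CC(G\cap F_w).
\]
If $N$ is large, then each set $G\cap F_w$ with $w\in W_N$ has at most one point, and the last sum vanishes. By \eqref{eq:decay},
\[
 \CC(G)\le2C_1A^{(2n+2)m}\Lambda<L^m,\quad\text{where }L=A^{2n+2}(3C_1\Lambda)^{1/m}.
\]
So there is an expanding map $G\to[0,L]^m$. By Kirszbraun's theorem, its inverse extends to a $1$-Lipschitz map on $[0,L]^m$. After rescaling, we have an $L$-Lipschitz map on $[0,1]^m$ whose image contains $G$.

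Apply this to an increasing sequence of non-empty finite sets whose union is dense in $F'$. By the Arzel\`a--Ascoli theorem, a subsequence of the resulting maps converges uniformly to an $L$-Lipschitz map $f$. The image of $f$ is compact and contains a dense subset of $F'$, so it contains $F'$. The stated bound for $L$ follows from $\Lambda=(2/\eta)^{\log A}$ and $\log A\le C(n)\log(2/\alpha)$.
\end{proof}

It remains to reduce the two theorems to this uniform situation.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c$ be as in Proposition \ref{prop:step}, and fix a countable dense set $\mathcal V\subset G(n,n-m)$. Suppose that \eqref{eq:small} holds at $x$ with $V$ and $\alpha$. Choose a rational $0<\alpha'<\alpha$ such that the left-hand side of \eqref{eq:small} is smaller than $\eps'=c(\alpha')^m/\log(2/\alpha')$. Then choose $V'\in\mathcal V$ with $\|\proj_V-\proj_{V'}\|<\alpha-\alpha'$, so that $X(x,V',\alpha')\subset X(x,V,\alpha)$. For some $k\in\N$, the point $x$ belongs to the set
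\[
 \bigl\{y\in\R^n:\mu\bigl(X^*(y,s,V',\alpha')\bigr)\le\eps'P_\mu(y,s)\text{ for all }0<s\le1/k\bigr\}.
\]
Thus $Z$ is covered by countably many sets of this form. Split each of them into countably many parts contained in balls of radius $1/(6k)$, and apply Proposition \ref{prop:quant} to each part with $\eta=\frac12,\frac13,\ldots$ The resulting maps extend to Lipschitz maps on $\R^m$, and their images cover $\mu$-almost all of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangent}]
Let $Z$ be as in Theorem \ref{thm:main}. It is enough to show that if $x\notin Z$, then every cone $X(0,V,\alpha)$ has positive measure for some $\nu\in\Tan(\mu,x)$. Since $x\notin Z$, there are $\delta>0$ and $r_i\downarrow0$ with
\[
 \mu\bigl(X^*(x,r_i,V,\alpha/2)\bigr)\ge\delta P_\mu(x,r_i).
\]
By \eqref{eq:growth}, the measures $\nu_i=P_\mu(x,r_i)^{-1}(T_{x,r_i})_\#\mu$ are uniformly bounded on each ball. So a subsequence converges weakly to a Radon measure $\nu$. The closure $K$ of $X^*(0,1,V,\alpha/2)$ is a compact subset of $X(0,V,\alpha)$, and $\nu(K)\ge\delta$ because $\nu_i(K)\ge\delta$ for all $i$. In particular $\nu\ne0$, so $\nu\in\Tan(\mu,x)$.

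The last assertion of the theorem follows by taking for $V$ the orthogonal complement of the given plane, and $\alpha=1/2$.
\end{proof}

\begin{remark}
(1) If $\mu\ll\HH^m$, then the sufficient conditions of Theorems \ref{thm:main} and \ref{thm:tangent} are also necessary for $m$-rectifiability. This is because such a rectifiable measure has positive finite density and a unique flat blow-up almost everywhere; see \cite[Chapter 16]{Mat95}. For singular measures no converse should be expected, since every measure with upper local dimension less than $m$ is $m$-rectifiable; see \cite{BK} and \cite[Corollary 1.2]{Bad}.

(2) Theorem \ref{thm:main} applies to all measures satisfying \eqref{eq:lowerzero}. For a fixed plane and symmetric cones, it therefore removes the dependence on $s$ from the constants in \cite{CKRS,KRS}, and it covers measures of dimension exactly $m$ as well.

(3) The only property of $\pi$ used in Propositions \ref{prop:step} and \ref{prop:quant} is that it is $1$-Lipschitz. They remain true for the cones $\{y:|\pi(y)-\pi(x)|<\alpha|y-x|\}$, where $\pi\colon\R^n\to\R^m$ is any fixed $1$-Lipschitz map.
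\end{remark}

\section{Examples and open problems}\label{sec:ex}

Two limitations of Theorem \ref{thm:main} can be read off from \cite{CKRS}. First, the infimum over $V$ cannot be taken before the upper limit, by \cite[Example 5.4]{CKRS}; see also the last remark in \cite{Kae}. Second, Lipschitz images cannot be replaced by Lipschitz graphs, by \cite[Example 5.5]{CKRS}. The measure in that example is called purely $1$-unrectifiable there, and what is proved is that it vanishes on regular $C^1$ curves. It is $1$-rectifiable in our sense, as Theorem \ref{thm:main} requires. This can also be seen directly: a construction step with contraction ratio $1/(2i^3)$ has entropy $\log i+O(1)$, so the upper local dimension is at most $1/3$ almost everywhere.

We now show that the dependence on $\alpha$ is optimal, even among self-similar measures of dimension larger than $m$. The idea is to stack a fraction $p$ of the mass in columns of $K$ pieces. This adds $p\log K$ to the entropy, but it produces conical densities only of order $p\alpha^m$, and $K$ can be a power of $1/\alpha$.

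\begin{example}\label{ex:sharp}
Let $1\le m\le n-1$. There is $C=C(m)$ such that for each $0<\alpha\le1$ one can find $V\in G(n,n-m)$ and a purely $m$-unrectifiable measure $\mu$ on $\R^n$ with
\[
 \mu\bigl(X(x,r,V,\alpha)\bigr)\le\frac{C\alpha^m}{\log(2/\alpha)}\,\mu\bigl(B(x,r)\bigr)
\]
for all $x\in\spt(\mu)$ and $r>0$.
\end{example}

\begin{proof}[Construction]
We may assume that $\alpha$ is small in terms of $m$, as the inequality is otherwise trivial for large $C$. It suffices to work in $\R^m\times\R$ with $V=\{0\}\times\R$. For larger $n$, one adds the remaining coordinate directions to $V$. Let $\pi$ be the projection onto $\R^m$.

Let $h=m+2$, and let $q$ be the largest integer with $8\alpha hq^{m+1}\le1$. For small $\alpha$ we have $q\ge\max\{e^4,m\}$, and $\log q$ is comparable to $\log(2/\alpha)$. Fix an integer $R\ge1/\alpha$ and put
\[
 K=q^m,\qquad\varrho=1/(4qR),\qquad p=2/\log q\le1/2.
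\]
Note that $R\ge hK$. Choose $2K$ distinct points $u_0,\ldots,u_{K-1},v_0,\ldots,v_{K-1}$ in $(2q)^{-1}\Z^m\cap[0,1)^m$. Let $\mu$ be the self-similar probability measure defined by the maps
\begin{align*}
 x&\mapsto\varrho x+(a+u_j,hj)\quad\text{with weight }(1-p)/(R^mK),\\
 x&\mapsto\varrho x+(a+v_i,hj)\quad\text{with weight }p/(R^mK^2),
\end{align*}
where $a\in\{0,\ldots,R-1\}^m$ and $i,j\in\{0,\ldots,K-1\}$.

These maps take $Q_0=[0,R]^{m+1}$ onto subcubes of side length $1/(4q)$, all contained in $\R^m\times[0,hK]$. We call a subcube \emph{single} or \emph{stacked} according to whether its map is of the first or the second type. Two different subcubes have projections at distance at least $1/(4q)$, unless both are stacked with the same $a$ and $i$. In that case they have the same projection and are at distance at least $h-1$. In particular the subcubes are disjoint. The local dimension of $\mu$ is then almost everywhere equal to the entropy of the weights divided by $\log(1/\varrho)$; see \cite[Chapter 11]{Fal}. The entropy is at least
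\[
 \log(R^mK)+p\log K=m\log(qR)+2m>m\log(1/\varrho).
\]
So the dimension exceeds $m$, and $\mu$ is purely $m$-unrectifiable.

Fix $x\in\spt(\mu)$, and let $Q_0\supset Q_1\supset\cdots$ be the construction cubes containing $x$. We claim that
\begin{equation}\label{eq:onelevel}
 \mu\bigl(X(x,r,V,\alpha)\setminus Q_1\bigr)\le Cp\alpha^m\mu\bigl(B(x,r)\bigr),
\end{equation}
and that the left-hand side vanishes for $r<1$. Let $s=\min\{r,2hK\}$. Suppose that $y\in\spt(\mu)\cap X(x,r,V,\alpha)\setminus Q_1$. Since $\alpha\le1/2$, the distance $|y-x|$ is at most twice the difference of the last coordinates. Hence $|y-x|\le s$ and
\[
 |\pi(y)-\pi(x)|<\alpha s\le1/(4q).
\]
So $y$ lies in a stacked cube with the same projection as $Q_1$, and $s\ge h-1$. There are at most $2s$ such cubes within distance $s$ of $x$.

The measure $\pi_\#\mu$ gives mass at most $R^{-m}$ to each cube $a+[0,1)^m$ with $a\in\Z^m$. It therefore gives mass at most $(4u/R)^m$ to each ball of radius $u\ge1$. Apply this with $u=\alpha s/\varrho\ge1$. By self-similarity, the points $y$ as above make up a proportion at most $(16q\alpha s)^m=(16\alpha s)^mK$ of the mass of each of these stacked cubes. Thus
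\[
 \mu\bigl(X(x,r,V,\alpha)\setminus Q_1\bigr)\le2\cdot16^m\,p\alpha^m\,\frac{s^{m+1}}{R^mK}.
\]
On the other hand, let $k=\lfloor(s-h+1)/(2h)\rfloor$. Then $0\le k<K\le R$ and $k+1\ge s/(4h)$. Consider the single cubes whose indices $(a,j)$ differ from those of $Q_1$ by at most $k$ in each coordinate. There are at least $(k+1)^{m+1}$ of them. All their points are within distance
\[
 \sqrt m(k+1)+hk+1\le h-1+2hk\le s
\]
of $x$. Hence $\mu(B(x,r))\ge(s/4h)^{m+1}/(2R^mK)$, and \eqref{eq:onelevel} follows.

By self-similarity, for every $l\ge0$ we now have
\[
 \mu\bigl(X(x,r,V,\alpha)\cap Q_l\setminus Q_{l+1}\bigr)\le Cp\alpha^m\mu\bigl(B(x,r)\cap Q_l\bigr),
\]
and the left-hand side vanishes if $r<\varrho^l$. Let $l_0\ge0$ be the least integer with $\varrho^{l_0}\le r$. Then $Q_{l_0+1}\subset B(x,r)$, and $\mu(Q_{l+1})\le\mu(Q_l)/2$ for all $l$. Summing over $l\ge l_0$ gives $\mu(X(x,r,V,\alpha))\le3Cp\alpha^m\mu(B(x,r))$. Since $p$ is comparable to $1/\log(2/\alpha)$, this is the required estimate.
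\end{proof}

For measures of dimension larger than $m$, the theorem of \cite{CKRS} allows one half of the cone to be removed. By Theorem \ref{thm:atom}, this is also possible for all purely $0$-unrectifiable measures. The next example, a product version of \cite[Example 5.3]{CKRS}, shows that it is not possible for purely $m$-unrectifiable measures when $m\ge1$.

\begin{example}
Let $m\ge1$ and $e=(0,\ldots,0,1)\in\R^{m+1}$. There is a purely $m$-unrectifiable measure $\mu$ on $\R^{m+1}$ such that for every $0<\alpha<1$
\[
 \lim_{r\downarrow0}\frac{\mu\bigl(X^+(x,r,e,\alpha)\bigr)}{\mu\bigl(B(x,r)\bigr)}=0
\]
for $\mu$-almost every $x$.
\end{example}

\begin{proof}[Construction]
Let $\nu$ be the distribution of $\sum_{k\ge1}\omega_k4^{-k}$, where the digits $\omega_k\in\{0,1\}$ are independent and $\omega_k=1$ with probability $1/(k+1)$. Since $\prod_kk/(k+1)=0$, the measure $\nu$ has no atoms. Let $\mu$ be the product of Lebesgue measure on $[0,1]^m$ and $\nu$. A set of finite $\HH^m$ measure meets almost every vertical line in a finite set, see \cite[Theorem 7.7]{Mat95}. So $\mu$ is purely $m$-unrectifiable by Fubini's theorem.

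Let $x=(z,y)$ with $z\in(0,1)^m$ and $y\in\spt(\nu)$. Let $I_k$ be the set of points of $\spt(\nu)$ which share their first $k$ digits with $y$. The points $y'>y$ of $\spt(\nu)$ whose digits first differ from those of $y$ at place $k$ satisfy $\frac234^{-k}\le y'-y\le\frac434^{-k}$. They form a set of $\nu$-measure at most $\nu(I_k)/k$. Given a small $r>0$, let $l$ be the least integer with $\frac234^{-l}\le r$. Then
\[
 \mu\bigl(X^+(x,r,e,\alpha)\bigr)\le C\sum_{k\ge l}4^{-km}\nu(I_k)/k\le C'r^m\nu(I_l)/l,
\]
where the constants depend on $m$ and $\alpha$. Since $\diam(I_l)\le r/2$, we also have $\mu(B(x,r))\ge c(m)r^m\nu(I_l)$. The claim follows because $l\to\infty$ as $r\downarrow0$.
\end{proof}

Finally, Mattila \cite{Mat88} considered the more general cones $\Gamma_x=\bigcup_{V\in\Gamma}(V+x)$, where $\Gamma\subset G(n,n-m)$ is a Borel set of positive invariant measure. Theorem \ref{thm:main} covers the sets $\Gamma$ with non-empty interior. We do not know what happens for the others.

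\begin{question}
Let $m\ge1$, let $\mu$ be purely $m$-unrectifiable, and let $\Gamma\subset G(n,n-m)$ be a Borel set of positive measure. Is it true that
\[
 \limsup_{r\downarrow0}\frac{\mu\bigl(\Gamma_x\cap B(x,r)\bigr)}{\mu\bigl(B(x,r)\bigr)}>0
\]
for $\mu$-almost every $x$?
\end{question}

\end{document}
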